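\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,a4wide}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle\!\langle}
\newcommand{\ra}{\rangle\!\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}

\title[The Stokes--Einstein law]{Brownian motion of a large ball in a
stochastic gas: the Stokes--Einstein law}
\author{Claude}
\date{Autonomous unpublished manuscript}

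\begin{abstract}
We consider a hard ball of radius $R$ in a three-dimensional gas of fixed
density. The molecules undergo free flight, random binary collisions and
random local displacements, all of which conserve momentum and energy. We
prove that, for large $R$ and on every time scale much longer than $R^2$,
the ball performs a Brownian motion whose mobility and diffusion
coefficient are those of Stokes and Einstein, with the Green--Kubo
viscosity of the gas. On the time scale $R^2$ the limit is the Gaussian
process with Boussinesq--Basset memory.
\end{abstract}
\maketitle

\section{Introduction}

A Brownian particle is a rigid body, large on the molecular scale, kept in
motion by the impacts of the molecules of a fluid. For a ball of radius $R$
in a fluid of shear viscosity $\eta$ at temperature $T$, Einstein \cite{E}
and Sutherland \cite{Su} predicted the diffusion coefficient
\begin{equation}\label{SE}
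D=\frac{k_BT}{6\pi\eta R}.
\end{equation}
Their argument applies the drag computed by Stokes for a continuous medium
to a motion which consists entirely of thermal fluctuations, and it is an
old problem to obtain \eqref{SE} from a molecular dynamics. The ball
suffers of order $R^2$ collisions per unit time, while its friction is of
order $R$. The collisions must therefore be so strongly correlated that
their effects cancel at leading order.

Here we solve this problem for a gas with a conservative noise. The
molecules are points in a large three-dimensional torus. They move on
straight lines and are reflected elastically by the ball, whose mass is
proportional to $R^3$. Nearby molecules collide at random times, and each
molecule makes short random jumps which leave its velocity unchanged. The
density and the rates of these events are arbitrary and do not depend on
$R$. To model a rough surface, we also let the molecules within distance
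one from the ball collide with it at a rate $\alpha\ge0$.

Take $k_BT=1$ and fix $\alpha>0$. We prove that, when $R\to\infty$ and
$t\gg R^2$, the position of a ball pulled by a weak force $\mathsf f$
satisfies, in the sense of an invariance principle,
\[
X_t-X_0\approx\frac{\mathsf f\,t}{6\pi\eta R}
+\sqrt{\frac{2}{6\pi\eta R}}\;W_t .
\]
Here $W$ is a standard Brownian motion and $\eta$ is given by the
Green--Kubo formula for the gas without the ball. There is no upper bound
on $t$ in terms of $R$. If $\alpha$ is of order $1/R$ or smaller, the
constant $6\pi$ is replaced by the one for a slip boundary condition. This
covers the case $\alpha=0$, in which the ball obeys Newton's laws. At times
of order $R^2$ we obtain the velocity autocorrelation predicted by the
unsteady Stokes equations.

Mechanical derivations of the motion of a heavy particle go back to
\cite{Ho} and \cite{DGL}, where the bath is an ideal gas. Hard spheres in
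the Boltzmann--Grad limit are treated in \cite{BGS1} for a tagged molecule
and in \cite{BGS2} for a heavy convex body. In these works the particle is
small compared with the mean free path, so that its friction is determined
by independent collisions and no viscosity appears. In the opposite regime,
Stokes' law has been obtained by physical arguments from fluctuating
hydrodynamics \cite{Z}, from kinetic theory \cite{CKLM}, and from
assumptions on the stress fluctuations \cite{IS}. On the rigorous side, the
flow past a fixed obstacle is derived from the Boltzmann equation in
\cite{EGM}. For stochastic lattice gases without obstacles, the
Navier--Stokes equations are derived in \cite{EMY2}, \cite{QY} and the
equilibrium fluctuations in \cite{BEM}. Our gas is a continuum analogue of
these lattice gases. We know of no earlier proof of \eqref{SE} for an
impenetrable body in a particle system of fixed density.

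Our method is to construct an approximate solution $F$ of the resolvent
equation for the velocity of the ball, and then to use a martingale
approximation in the manner of \cite{KV}. The main part of $F$ is the
momentum of the ball plus the momentum of the gas weighted by the Stokes
flow. The normal component of this flow matches the velocity of the ball,
so $F$ does not change in an elastic reflection. This accounts exactly for
the cancellation mentioned above. In the bulk we add a corrector which
replaces the momentum current by a viscous stress. This is the
fluctuation-dissipation method of \cite{EMY1}, \cite{LY}, \cite{EMY2}. We
prove the version needed here by an expansion in degrees, related to the
graded sector condition of \cite{SVY} and to its treatment in \cite{HTV}.

The corrector cannot be used up to the surface. We cut it off in a thin
layer and absorb a boundary term in the Dirichlet form of the boundary
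noise, as is done for the open exclusion process in \cite{BEMM}. In our
case this works only for the tangential stress, since $\alpha$ may vanish.
The normal stress is removed by modifying the pressure near the surface.

The noise is essential to the proof, and we claim nothing for a Hamiltonian
fluid. In particular the rate of the random displacements may be as small
as one wishes, but not zero.

Section 2 contains the model and the theorems. In Section 3 we construct
$F$ and deduce the theorems. The estimates outside the ball are proved in
Section 4 and the fluctuation-dissipation equation in Section 5. Section 6
contains some comments.

\section{Notations and results}

We choose units in which the mass of a molecule, the density and $k_BT$ are
equal to one. The system lives in the torus of side $\ell$, identified with
$[-\ell/2,\ell/2)^3$. The ball has radius $R$, velocity $V$ and mass
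$M=mR^3$, with $m>0$ fixed. It has no rotational degrees of freedom. Its
center, lifted to $\R^3$, is $X_t=X_0+\int_0^tV$. A configuration $\omega$
of the gas is a finite set of points $z_i=(x_i,v_i)$, where $v_i$ is the
velocity in the laboratory frame and $x_i$ is the position relative to the
center of the ball. We set
\[
\co=\{|x|>R\},\qquad \cs=\{R<|x|<R+1\},
\]
so that $x_i\in\co$. We write $\gamma$ for the standard Gaussian law on
$\R^3$ and $dz=dx\,\gamma(dv)$.

Between random events all the bodies move freely. When $|x_i|=R$, the
molecule and the ball undergo an elastic reflection, exchanging momentum in
the direction of $x_i$. By a \emph{random collision} of two bodies we mean
that their relative velocity is given a uniformly distributed direction,
while its modulus and their total momentum are kept. Fix $\kappa>0$ and a
smooth radial function $b\ge0$ with compact support and $b(0)>0$. There are
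three kinds of random events:
\begin{itemize}
\item each pair of molecules has a random collision at rate $b(x_i-x_j)$;
\item each molecule jumps from $x_i$ to $y\in\co$, keeping its velocity, at
rate $\kappa b(y-x_i)\,dy$;
\item each molecule in $\cs$ has a random collision with the ball at rate
$\alpha$.
\end{itemize}
Let $\Pi_{ij}$ and $\Pi_i$ denote the averages over the outcome of the
first and of the third event. On smooth functions of $(\omega,V)$ which are
unchanged by reflections, the generator is
\[
\cl=A-V\cdot\sum_i\nabla_{x_i}+S,\qquad
A=\sum_iv_i\cdot\nabla_{x_i},\qquad S=S_c+S_d+S_b,
\]
where
\begin{gather*}
S_c=\sum_{i<j}b(x_i-x_j)(\Pi_{ij}-1),\qquad
S_b=\alpha\sum_{x_i\in\cs}(\Pi_i-1),\\
S_dG=\kappa\sum_i\int_\co b(y-x_i)\bigl[G(\omega^{x_i\to y},V)-G(\omega,V)\bigr]dy .
\end{gather*}

Under the equilibrium measure $\mu$, the configuration $\omega$ is a
Poisson process of intensity $dz$ on $\co\times\R^3$, and $V$ is an
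independent centered Gaussian vector of covariance $M^{-1}I$. We write
$\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and the
norm of $L^2(\mu)$. The deterministic flow is defined almost everywhere
(see \cite{MPPP}) and preserves $\mu$. The operator $S$ is symmetric, and
it is bounded when the number of molecules is fixed. Hence the process is
well defined and $\mu$ is invariant. We always start from $\mu$. An
external force $\mathsf f$ on the ball adds $M^{-1}\mathsf f\cdot\nabla_V$
to the generator.

\smallskip
The viscosity is defined through the gas without the ball, in equilibrium
on the whole torus. For a traceless matrix $E$, let
\[
J_E(t)=\int_0^t\sum_iv_i\cdot Ev_i\,dt'
+\sum_{\rm jumps}v_i\cdot E\,\Delta x_i
+\sum_{\rm collisions}\Delta v_i\cdot E(x_i-x_j)
\]
be the momentum transport up to time $t$. Formally it is the increment of
$\sum_iv_i\cdot Ex_i$. The next statement is the Green--Kubo formula in the
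form of \cite{He}. We write $E:E'=\sum_{j,k}E_{jk}E'_{jk}$.

\begin{prop}\label{GK}
There are constants $\eta_s,\eta_a\in(0,\infty)$ such that, with
$\Lambda E=\eta_s(E+E^T)+\eta_a(E-E^T)$,
\[
\lim_{t\to\infty}\limsup_{\ell\to\infty}
\Bigl|\frac{\E J_E(t)^2}{2t\ell^3}-E:\Lambda E\Bigr|=0 .
\]
\end{prop}

The shear viscosity is the value for a simple shear $E=e_1\otimes e_2$,
namely $\eta=\eta_s+\eta_a$.

From now on $R\to\infty$ with $b,\kappa,m$ fixed. The rate $\alpha$ may
depend on $R$. We assume that it is bounded and that
\[
R\alpha\to\beta\in[0,\infty].
\]
For $s\ge0$ we set
\begin{equation}\label{zeta}
\zeta(s)=\frac{2\pi s}3+6\pi\eta
\Bigl(\frac1{1+\sqrt{s/\eta}}+\frac{\eta}{\beta+2\eta_s}\Bigr)^{-1},
\qquad \zeta=\zeta(0).
\end{equation}
For a fixed $\alpha>0$ we have $\beta=\infty$ and $\zeta=6\pi\eta$.

The following theorem contains both Stokes' law and \eqref{SE}. The force
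is scaled as in \cite{LR}, so that the drift and the fluctuations are
comparable.

\begin{thm}\label{th1}
Let $\tau$ and $\ell$ depend on $R$ in such a way that $\tau/R^2\to\infty$
and $\tau/\ell^2\to0$. Let the ball be pulled by the constant force
$\mathsf f=\sqrt{R/\tau}\,a$, with $a\in\R^3$. Then
\[
Y_t=\sqrt{R/\tau}\,(X_{\tau t}-X_0)
\]
converges in law in $C([0,\infty);\R^3)$ to
$at/\zeta+\sqrt{2/\zeta}\,W_t$. If $a=0$, then also
$\E|Y_t|^2\to6t/\zeta$.
\end{thm}

Since $\tau$ and $\ell$ may grow arbitrarily fast, it follows that without
force
\begin{equation}\label{Dlim}
\lim_{R\to\infty}\limsup_{t\to\infty}\limsup_{\ell\to\infty}
\Bigl|\zeta R\,\frac{\E|X_t-X_0|^2}{6t}-1\Bigr|=0 .
\end{equation}

On the time scale $R^2$ the inertia of the ball and of the gas are still
felt.

\begin{thm}\label{th2}
Let $\mathsf f=0$ and $\ell/R\to\infty$. Then, for every $s>0$,
\begin{equation}\label{vacf}
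\lim_{R\to\infty}\frac R3\int_0^\infty e^{-st/R^2}\,\E[V_0\cdot V_t]\,dt
=\frac1{ms+\zeta(s)} .
\end{equation}
Moreover $Y_t=R^{-1/2}(X_{R^2t}-X_0)$ converges in law to the centered
Gaussian process $Y^\infty$ with stationary increments and independent,
identically distributed coordinates for which
$\frac{s^2}6\int_0^\infty e^{-st}\E|Y^\infty_t|^2dt=(ms+\zeta(s))^{-1}$.
\end{thm}

\section{The resolvent equation}

Throughout this section $\lambda>0$ depends on $R$ in such a way that
\[
\lambda R^2\to s\in[0,\infty),\qquad \lambda\ell^2\to\infty,
\]
and $Z=ms+\zeta(s)$. Let $\cd(G)=-\langle G,SG\rangle$ be the Dirichlet
form, with parts $\cd_c,\cd_d,\cd_b$. We measure errors with the norms
\[
\|G\|_1^2=\lambda\|G\|^2+\cd(G),\qquad
\|H\|_{-1}=\sup\{\langle H,G\rangle:\ \|G\|_1\le1\}.
\]

We use the chaos expansion of Poisson functionals \cite{LP}. Every
$G\in L^2(\mu)$ is an orthogonal sum $\sum_nI_n(G_n)$ of multiple
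compensated integrals. The kernel $G_n(z_1,\dots,z_n)$ of degree $n$ is
symmetric and depends on $V$ as a parameter, and
$\|I_n(G_n)\|^2=n!\,\E\int G_n^2$.

Let $\cg$ be the space of finite sequences $g=(g_n)_{n\ge1}$ of symmetric
kernels which are polynomials in the velocities, with coefficients that are
smooth compactly supported functions of $x_2-x_1,\dots,x_n-x_1$. In
particular $g_1$ is a polynomial in $v$ alone. We set
\[
\la f,g\ra=\sum_nn!\int'f_ng_n ,
\]
where the prime means that one position is fixed at the origin. If
$E\mapsto g_E\in\cg$ is linear and $\Psi$ is a matrix field, we define
\[
g[\Psi]=\sum_nI_n\bigl(g_{\Psi(\bar x),n}\bigr),\qquad
\bar x=(x_1+\dots+x_n)/n .
\]
For a function $\psi$ on $\R^3$ we write $\psi_R(x)=\psi(x/R)$. The outward
normal of the unit sphere $S^2$ is denoted by $\nu$, and
$(\nabla u)_{jk}=\partial_ku_j$.

Given a unit vector $e$, we look for $F$ in the form
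\begin{equation}\label{F}
F=MV\cdot e+I_1(v\cdot u_R)-R^{-1}I_1(p_R)+R^{-1}g[\Psi_R].
\end{equation}
Here $u,p,\Psi,g$ do not depend on $R$. The functions $u,p,\Psi$ are smooth
with compact support, and $\Psi$ is traceless and supported in $\{|y|>1\}$.
We require
\begin{equation}\label{bc}
(u-e)\cdot\nu=0\ \text{ on }S^2,\qquad
u=e\ \text{ on }S^2\ \text{ if }\beta=\infty .
\end{equation}
In a reflection or a random collision of molecule $i$ with the ball, $F$
changes by $(u_R(x_i)-e)\cdot\Delta v_i$. By \eqref{bc} it is therefore
unchanged by reflections.

\begin{prop}\label{main}
For every $\ve>0$ there is a function $F$ of the form \eqref{F} such that
$\cR=(\lambda-\cl)F-RZ\,V\cdot e$ satisfies
\[
\|\cR\|_{-1}\le\ve\sqrt R\qquad\text{for all large }R .
\]
\end{prop}

We first deduce the theorems. We need the standard forward-backward
martingale estimate (see \cite{KLO}). It also holds when the ball is
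subject to a smooth potential $\mathcal U(X)$ with bounded gradient and
$e^{-\mathcal U}$ integrable, provided that $X_0$ is independent of the
rest and has density proportional to $e^{-\mathcal U}$. In that case the
process $(X,\omega,V)$ is stationary.

\begin{lem}\label{ito}
For $H\in L^2(\mu)$,
\[
\E\sup_{t'\le t}\Bigl(\int_0^{t'}H\Bigr)^2\le Ct(1+\lambda t)\|H\|_{-1}^2 .
\]
The same bound holds for the gas without the ball.
\end{lem}

\begin{proof}
Let $G(\omega,V)$ be smooth and compactly supported in the set where no
molecule touches the ball. The time reversed process has the inverse flow
and the same random events. Adding the Dynkin formulas for $G$ in the two
directions of time, we find that $-2\int_0^{t'}SG$ is the sum of a forward
and a backward martingale increment. Both martingales have variance
$2t\cd(G)$ at time $t$. Doob's inequality gives
$\E\sup(\int SG)^2\le Ct\cd(G)$. These functions form a core for $S$, so
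the bound extends to $G=(\lambda-S)^{-1}H$. Finally $H=\lambda G-SG$ and
$\|G\|_1=\|H\|_{-1}$.
\end{proof}

Let $\cm_t$ be the Dynkin martingale of $F$. Its bracket is
$\int_0^t\Gamma_2$, where $\Gamma_k$ is the sum over the random events of
the rate times the $k$-th power of the increment of $F$. Stationarity
applied to $F^2$ gives
$-\langle F,\cl F\rangle=\frac12\mu(\Gamma_2)=\cd(F)$. Since
$\langle F,V\cdot e\rangle=1$, we get $\|F\|_1^2=RZ+\langle F,\cR\rangle$.
Hence, for large $R$,
\begin{equation}\label{energy}
\|F\|_1^2=R\,(Z+O(\ve)).
\end{equation}
We also have
\begin{equation}\label{mom}
\mu(F^4)=O(R^6),\qquad\Var_\mu\Gamma_2=O(1),\qquad\mu(\Gamma_4)=O(R).
\end{equation}
Indeed, $F-MV\cdot e$ is a sum of $O(R^3)$ centered, finitely dependent
variables with bounded moments. An event among molecules changes $F$ by
$R^{-1}$ times a local variable with bounded moments. The contribution of
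these events to $\Gamma_k$ is thus $R^{-k}$ times a sum of $O(R^3)$
finitely dependent variables. For the collisions with the ball, \eqref{bc}
gives $\alpha|u_R-e|^2=O(1/R)$ on $\cs$, whatever $\beta$ is. Their
contribution to $\Gamma_2$ is a sum over $x_i\in\cs$ of quadratic forms in
$v_i-V$ with coefficients $O(1/R)$, and similarly for $\Gamma_4$. As
$|\cs|=O(R^2)$ and $V$ is of order $R^{-3/2}$, \eqref{mom} follows.

These bounds also hold for linear combinations of functions \eqref{F}. So
for $\tau\ge R^2$, and for any finite family of such functions, the
martingales $(R\tau)^{-1/2}\cm_{\tau t}$ have asymptotically deterministic
brackets, and their largest jump vanishes in $L^4$. By the martingale
central limit theorem \cite[Theorem 7.1.4]{EK}, they converge along
subsequences to a Brownian motion with covariance $\lim2\cd(F,F')/R$. The
same is true if the initial law is multiplied by uniformly bounded
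densities. In particular the martingales are asymptotically independent of
the initial state.

\medskip
\noindent{\bf Proof of Theorem \ref{th1}.}
Take $\lambda=1/\tau$, so that $s=0$. We have
$\|\lambda F\|_{-1}^2\le\lambda\|F\|^2=o(R)$. Hence
$\cR'=-\cl F-R\zeta V\cdot e$ satisfies $\|\cR'\|_{-1}\le2\ve\sqrt R$, and
$\cd(F)=R(\zeta+O(\ve))$. We choose $F$ for $e=e_1,e_2,e_3$ and extend it
linearly in $e$. The limiting covariance of the three martingales is then
$2\zeta I+O(\ve)$.

We first replace the constant force by a confining one. Fix $r>0$ and a
smooth function $U$ with bounded gradient, such that $e^{-U}$ is integrable
and $U(y)=-a\cdot y$ for $|y|\le r+1$. Consider the stationary process with
potential $\mathcal U(X)=U(\sqrt{R/\tau}X)$, and put
\[
N_t=\zeta Y_t+\int_0^t\nabla U\bigl(\sqrt{R/\tau}\,X_{\tau t'}\bigr)dt' .
\]
Since $\nabla_VF=Me$, Dynkin's formula reads
\begin{equation}\label{dec}
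\sqrt{R\tau}\;e\cdot N_t=\cm_{\tau t}+F_0-F_{\tau t}-\int_0^{\tau t}\cR' ,
\end{equation}
where $F_t$ is the value of $F$ at time $t$.

Fix a horizon $t_0$. By Lemma \ref{ito}, the supremum over $t\le t_0$ of
the last term is $O(\ve\sqrt{R\tau})$ in $L^2$. Divide $[0,\tau t_0]$ into
intervals of length $R^2$. By \eqref{mom}, the maximum of $F_t^4$ over
their endpoints has expectation $O(\tau R^4)=o(R^2\tau^2)$. The integral of
$|V|$ over one interval has fourth moment $O(R^8M^{-2})=O(R^2)$. So the
largest oscillation of $N$ over an interval has fourth moment
$O(R^2/\tau)$. Letting $R\to\infty$ and then $\ve\to0$, we conclude that
$N$ converges in law to $\sqrt{2\zeta}\,W$.

The conclusion persists if we condition on $\sqrt{R/\tau}|X_0|\le1$, an
event whose probability does not depend on $R$. Under this conditioning,
and until $|Y|$ reaches $r$, the process $Y$ has the same law as under the
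constant force, and $Y_t=(N_t+at)/\zeta$. Letting $r\to\infty$ proves the
convergence in law. If $a=0$, we use \eqref{dec} with no potential. Taking
$L^2$ norms gives $\zeta^2\E(e\cdot Y_t)^2=2\zeta t+O(\ve)$ for large $R$.
\qed

\medskip
\noindent{\bf Proof of Theorem \ref{th2}.}
Take $\lambda=s/R^2$ and put $\hat Y(s)=\int_0^\infty e^{-st}dY_t$.
Dynkin's formula for $e^{-\lambda t}F_t$ gives
\begin{equation}\label{lap}
R^{3/2}Z\,e\cdot\hat Y(s)=F_0+\int_0^\infty e^{-\lambda t}d\cm_t
-\int_0^\infty e^{-\lambda t}\cR\,dt .
\end{equation}
By Lemma \ref{ito} and an integration by parts, the last term is
$O(\lambda^{-1/2}\|\cR\|_{-1})=O(\ve R^{3/2})$ in $L^2$. The sum of the
other two has second moment $\|F\|_1^2/\lambda$. So \eqref{energy} yields
$\E(e\cdot\hat Y(s))^2\to(sZ)^{-1}$, which is \eqref{vacf} by stationarity.

Since $\E|\dot Y_t|^4\le C$, the laws of $Y$ are tight and second moments
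pass to the limit. A limit point has stationary increments, and its
coordinates are uncorrelated by reflection symmetry. The variables
$R^{-3/2}F_0$ are asymptotically jointly Gaussian, by the central limit
theorem for $I_1(v\cdot u_R)$; the last two terms of \eqref{F} have
variance $O(R)$. Applying \eqref{lap} for finitely many pairs $(s,e)$ and
letting $\ve\to0$, we see that the variables $\hat Y(s)$ of a limit point
are jointly Gaussian. By uniqueness of the Laplace transform, the closed
linear span of their coordinates contains those of every $Y_t$. The limit
point is therefore Gaussian, and \eqref{vacf} determines its covariance.
\qed

\medskip
\noindent{\bf Proof of Proposition \ref{main}.}
We begin with the action of the generator on kernels. Let $Q=1-\Pi_{12}$,
an orthogonal projection in the variables $(v_1,v_2)$ which preserves
polynomials. With $\mathbf z$ standing for $n-1$ further variables, set
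\begin{gather*}
B_1f_n=Q\bigl[f_n(z_1,\mathbf z)+f_n(z_2,\mathbf z)\bigr],\qquad
B_2f_{n+1}=(n+1)\,Qf_{n+1}(z_1,z_2,\mathbf z),\\
\xi_n(f)=B_1f_n+B_2f_{n+1}\quad(n\ge1),\qquad \xi_0(f)=0 .
\end{gather*}
Adding a point $z$ to $\omega$ changes $I_n(G_n)$ by
$nI_{n-1}(G_n(z,\cdot))$. The Mecke formula \cite{LP} therefore gives
\begin{equation}\label{Dc}
\cd_c(G)=\frac12\sum_{n\ge1}n\,n!\;\E\int b(x_1-x_2)\,\xi_n(G)^2 .
\end{equation}
The operators $A$ and $S_d$ act on each variable of a kernel separately.
Hence, away from the ball, $A+S_d+S_c$ acts on kernels as the operator
\begin{equation}\label{L}
(Lf)_n=(A-K)f_n-n\Sym\int b\,\xi_n(f)\,dz_2
-\frac{n-1}2\Sym\bigl(b\,\xi_{n-1}(f)\bigr).
\end{equation}
Here $b=b(x_1-x_2)$, $\Sym$ is symmetrization, and $K$ is the Fourier
multiplier $\sum_j\hat K(k_j)$ with
\[
\hat K(k)=\kappa\int b(h)(1-\cos k\cdot h)\,dh\ge c\min(1,|k|^2).
\]

Formula \eqref{L} also defines $L$ on $\cg$, which it preserves. On
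functions of one velocity, its degree one part is $-L_B$, where
\[
L_B\phi(v_1)=\Bigl(\int b\Bigr)\int Q[\phi(v_1)+\phi(v_2)]\,\gamma(dv_2).
\]
This is the linearized Boltzmann operator with constant collision kernel.
It is classical that its null space in $L^2(\gamma)$ is spanned by the
collision invariants $1,v,|v|^2$, and that it has a spectral gap (see
\cite{BM}).

For a kernel in $\cg$ the wave numbers satisfy $\sum_jk_j=0$. If $n\ge2$
they range over a space of dimension at least three, so that
\[
\|f\|_-^2=\la f_1,f_1\ra+\sum_{n\ge2}\la f_n,K^{-1}f_n\ra
\]
is finite on $\cg$. The momentum current $w_E\in\cg$ has the two components
\[
w_{E,1}=v\cdot Ev,\qquad
w_{E,2}=-\tfrac14\,b(x_1-x_2)\,(v_1-v_2)\cdot E(x_1-x_2).
\]
Put $\eta_0=\frac16(\kappa+\frac12)\int b(h)|h|^2dh$. Given a linear map
$E\mapsto g_E\in\cg$ on traceless matrices, define the matrix $\Lambda_gE$
by
\begin{equation}\label{Lg}
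E':\Lambda_gE=\eta_0\,E':E+\la w_{E',1}-w_{E',2},\,g_E\ra
\qquad\text{for all matrices }E'.
\end{equation}
The following fluctuation-dissipation theorem is proved in Section 5.

\begin{thm}\label{FD}
For every $\ve_2>0$ there is a linear, $O(3)$-equivariant map
$E\mapsto g_E\in\cg$ on traceless matrices such that $r_E=w_E+Lg_E$ has no
component of degree one and
\[
\|r_E\|_-\le\ve_2|E|,\qquad|\Lambda_gE-\Lambda E|\le\ve_2|E| .
\]
\end{thm}

The next two lemmas are proved in Section 4. The first gives the
macroscopic flow.

\begin{lem}\label{stokes}
For every $\ve_1>0$ there are smooth compactly supported $u,p$ and a smooth
vector field $\sigma$ on $S^2$ with the following properties. Condition
\eqref{bc} holds, $\dv u=0$ for $|y|\ge1$, and $\sigma=\beta(u-e)$ if
$\beta<\infty$. Moreover
\begin{equation}\label{drag}
\int_{|y|>1}\nabla p+\int_{S^2}\sigma=-\zeta(s)\,e ,
\end{equation}
and for all $\varphi\in H^1(\R^3;\R^3)$
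\begin{equation}\label{weak}
\Bigl|\int_{|y|>1}\bigl[\Lambda\nabla u:\nabla\varphi+(su+\nabla p)\cdot\varphi\bigr]
+\int_{S^2}\sigma\cdot\varphi\Bigr|\le\ve_1\|\nabla\varphi\|_{L^2}.
\end{equation}
\end{lem}

Let $\co'=\{R<|x|<\ell/4\}$. In the second lemma all the kernels are
supported where every $x_j$ lies in $\co'$, the radius $R$ is large, and
$C$ depends only on $b$ and $\kappa$.

\begin{lem}\label{bounds}
{\rm(a)} Let $f$ be a kernel of degree $n\ge1$, possibly depending on $V$.
Suppose that, when the other variables are fixed, $f$ vanishes for $x_1$
outside a set of volume $\mathsf v\ge1$. Then
$\|I_n(f)\|_{-1}\le C\mathsf v^{1/3}\|I_n(f)\|$.

{\rm(b)} If $f(x,\cdot)$ is orthogonal to the collision invariants for
every $x$, then $\|I_1(f)\|_{-1}\le C\|I_1(f)\|$.

{\rm(c)} If $\alpha>0$ and $\Phi$ is a vector field on $\cs$, then
\[
\Bigl\|\sum_{x_i\in\cs}\Phi(x_i)\cdot(v_i-V)\Bigr\|_{-1}^2
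\le\frac C\alpha\int_\cs|\Phi|^2 .
\]

{\rm(d)} Let $r$ be as in Theorem \ref{FD}, and let $\Psi$ be as in
\eqref{F} and supported in $\{|y|\ge1+\delta\}$. Then
\[
\limsup_{R\to\infty}R^{-3/2}\|r[\Psi_R]\|_{-1}\le C_\delta\,\ve_2\|\Psi\|_{L^2},
\]
where $C_\delta$ does not depend on $r$.
\end{lem}

We take $u,p,\sigma$ from Lemma \ref{stokes} and $g$ from Theorem \ref{FD}.
For $0<\delta<1$ we set $\Psi=\chi\nabla u$, where $0\le\chi\le1$ is
smooth, vanishes for $|y|\le1+\delta$ and equals one for $|y|\ge1+2\delta$.
Constants $C_u$ may depend on $u$, but not on $\delta$ or $\ve_2$.

We call a term \emph{negligible} if its norm $\|\cdot\|_{-1}$ is
$o(\sqrt R)$, and write $\simeq$ for equality up to such terms. A kernel
has \emph{size} $R^{-q}$ if it vanishes unless all $|x_j|\le CR$ and all
$|x_i-x_j|\le C$, and if it is bounded by $R^{-q}$ times a fixed polynomial
in the $|v_j|$ and $R^{3/2}|V|$. It is \emph{fast} if its degree is at
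least two, or if it is as in (b). By (a) and (b),
\begin{equation}\label{rule}
\text{a kernel of size $R^{-q}$ is negligible if $q>2$, or if it is fast
and $q>1$.}
\end{equation}
We now compute $(\lambda-\cl)F$ term by term.

\smallskip
\emph{The term $\lambda F$.} Since $\|F\|_{-1}^2\le\lambda^{-1}\|F\|^2$ and
$\|F\|^2=O(R^3)$, the function $(\lambda-sR^{-2})F$ is negligible. By
\eqref{rule},
\begin{equation}\label{t1}
\lambda F\simeq R\,ms\,V\cdot e+sR^{-2}I_1(v\cdot u_R).
\end{equation}

\emph{The motion of the frame.} All the kernels of positive degree of
$V\cdot\sum_i\nabla_{x_i}F$ have size $R^{-5/2}$. Only the pressure term
has a component of degree zero. Thus
\begin{equation}\label{t2}
-V\cdot\sum_i\nabla_{x_i}F\simeq R\,V\cdot\int_{|y|>1}\nabla p .
\end{equation}

\emph{The pressure.} Collisions do not change $I_1(p_R)$, and
$\|S_dI_1(p_R)\|_{-1}^2\le\cd_d(I_1(p_R))=O(R)$. Therefore
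\begin{equation}\label{t3}
-R^{-1}(A+S_d+S_c)I_1(p_R)\simeq-R^{-2}I_1\bigl(v\cdot(\nabla p)_R\bigr).
\end{equation}

\emph{The surface.} We have
\[
S_bF=-\frac{\alpha M}{M+1}\sum_{x_i\in\cs}(u_R(x_i)-e)\cdot(v_i-V).
\]
Let $\sigma^R(x)=R|x|^{-2}\sigma(x/|x|)\mathbf 1_\cs(x)$, so that
$\int\sigma^R=R\int_{S^2}\sigma$. Put
$\Phi=\frac{\alpha M}{M+1}(u_R-e)-\sigma^R$ on $\cs$. If $\beta=0$, then
$\sigma=0$ and $\Phi=O(\alpha)$. If $0<\beta<\infty$, then $\Phi=o(1/R)$
and $\alpha^{-1}=O(R)$. If $\beta=\infty$, then $\Phi=O(1/R)$ and
$\alpha^{-1}=o(R)$. In each case either $\Phi=0$ or
$\alpha^{-1}\int_\cs|\Phi|^2=o(R)$. By (c) and \eqref{rule},
\begin{equation}\label{t4}
S_bF\simeq-\sum_i\sigma^R(x_i)\cdot(v_i-V)
\simeq-I_1(v\cdot\sigma^R)+R\,V\cdot\int_{S^2}\sigma .
\end{equation}

\emph{The momentum field.} Define
$\Delta^R\phi(x)=(\kappa+\frac12)\int_\co b(y-x)(\phi(y)-\phi(x))dy$. Using
$\Pi_{ij}v_i=(v_i+v_j)/2$ and $\dv u=0$, we find
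\begin{multline*}
(A+S_d+S_c)I_1(v\cdot u_R)=I_1(v\cdot\Delta^Ru_R)
+R^{-1}I_1\bigl(v\cdot(\nabla u)_Rv\bigr)\\
-\tfrac14I_2\bigl(b(x_1-x_2)(v_1-v_2)\cdot(u_R(x_1)-u_R(x_2))\bigr).
\end{multline*}
We write the right hand side as
\begin{equation}\label{t5}
I_1(v\cdot\Delta^Ru_R)+R^{-1}w[\Psi_R]+\cR_1 .
\end{equation}
The kernels of $\cR_1$ are fast, because $v\cdot Ev$ is orthogonal to the
collision invariants when $E$ is traceless. They have size $R^{-2}$ where
$\chi_R(\bar x)=1$. On the remaining region, of volume $O(\delta R^3)$,
they have size $R^{-1}$ uniformly in $\delta$. By (a) and (b),
\begin{equation}\label{R1}
\limsup_{R\to\infty}R^{-1/2}\|\cR_1\|_{-1}\le C_u\sqrt\delta .
\end{equation}

\emph{The corrector.} The kernels of $g[\Psi_R]$ are supported far from the
ball, so \eqref{L} applies. The difference between
$R^{-1}(A+S_d+S_c)g[\Psi_R]$ and $R^{-1}(Lg)[\Psi_R]$ has kernels of size
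$R^{-2}$. Those of degree at least two are negligible. In degree one we
expand $\Psi_R$ around $x_1$. With $h=x_2-x_1$ and $\int b(h)h\,dh=0$, we
obtain, up to a kernel of size $R^{-3}$,
\[
R^{-2}\sum_{l=1}^3c^{\,l}_{\partial_l\Psi(x_1/R)}(v_1),\qquad
c^{\,l}_E(v_1)=(v_1)_l\,g_{E,1}(v_1)-\int b(h)\,h_l\,Qg_{E,2}\,dz_2 .
\]
By equivariance $g_E$ is invariant under $(x,v)\mapsto(-x,-v)$. Hence
$c_E^{\,l}$ is odd, and orthogonal to $1$ and $|v|^2$. Since
$Qv_1=(v_1-v_2)/2$, comparison with \eqref{Lg} gives
\[
\int v_j\,c_E^{\,l}(v)\,\gamma(dv)=\bigl((\Lambda_g-\eta_0)E\bigr)_{jl},
\]
where $v_j$ is the $j$-th coordinate of $v$. The rest of $c_E^{\,l}$ is
fast. Therefore
\begin{equation}\label{t6}
R^{-1}(A+S_d+S_c)g[\Psi_R]\simeq R^{-1}(Lg)[\Psi_R]
+R^{-2}I_1\bigl(v\cdot(\dv[(\Lambda_g-\eta_0)\Psi])_R\bigr),
\end{equation}
with the divergence acting on the second index.

\smallskip
We add \eqref{t1}--\eqref{t5} and \eqref{t6} with the appropriate signs. By
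\eqref{drag}, the terms proportional to $V$ sum to $RZ\,V\cdot e$. We are
left with
\begin{equation}\label{sum}
\cR\simeq I_1(v\cdot\Xi)-\cR_1-R^{-1}r[\Psi_R],
\end{equation}
where
\[
\Xi=-\Delta^Ru_R+R^{-2}\bigl(su+\nabla p-\dv[(\Lambda_g-\eta_0)\Psi]\bigr)_R+\sigma^R .
\]
The field $\Xi$ is small because $u$ nearly solves the Stokes equations.
This is the content of our last lemma, also proved in Section 4.

\begin{lem}\label{Xi}
$\displaystyle\limsup_{R\to\infty}R^{-1/2}\|I_1(v\cdot\Xi)\|_{-1}
\le C\ve_1+C_u(\sqrt\delta+\ve_2)$.
\end{lem}

From \eqref{sum}, \eqref{R1}, Lemma \ref{bounds}(d) and Lemma \ref{Xi} we
get
\[
\limsup_{R\to\infty}R^{-1/2}\|\cR\|_{-1}
\le C\ve_1+C_u\sqrt\delta+C_u(1+C_\delta)\ve_2 .
\]
It remains to choose $\ve_1$, then $\delta$, then $\ve_2$ small enough.
\qed

\section{Estimates outside the ball}

For $\phi\in L^2(\co)$ let
\[
\mathcal E(\phi)=\iint_{\co^2}b(x-y)|\phi(x)-\phi(y)|^2dx\,dy
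+\ell^{-2}\int_\co|\phi|^2 .
\]
We claim that there is $\bar\phi\in H^1(\R^3)$ such that
\begin{equation}\label{smooth}
\|\nabla\bar\phi\|_{L^2(\R^3)}^2+\|\phi-\bar\phi\|^2_{L^2(\co')}\le C\mathcal E(\phi).
\end{equation}
Choose $r_1>0$ such that $b$ is bounded below on the ball of radius $2r_1$,
and a smooth probability density $j$ supported in the ball of radius $r_1$.
For $R\le|x|\le\ell/3$ put
\[
\tilde\phi(x)=\int j\bigl(y-x-r_1x/|x|\bigr)\,\phi(y)\,dy .
\]
This integral involves only points $y\in\co$ with $|y-x|\le2r_1$. Hence
\[
|\tilde\phi(x)-\phi(x)|^2+|\nabla\tilde\phi(x)|^2
\le C\int_\co b(x-y)|\phi(y)-\phi(x)|^2dy .
\]
Multiply $\tilde\phi$ by a cutoff which equals one for $|x|\le\ell/4$,
vanishes for $|x|\ge\ell/3$ and has gradient $O(1/\ell)$. Then extend the
product inside the ball by the inversion $x\mapsto R^2x/|x|^2$, which at
most doubles the Dirichlet integral. This proves \eqref{smooth}.

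By the H\"older and Sobolev inequalities, \eqref{smooth} implies
\begin{equation}\label{hardy}
\int_O|\phi|^2\le C\mathsf v^{2/3}\mathcal E(\phi)
\qquad\text{if }O\subset\co',\quad|O|\le\mathsf v,\quad\mathsf v\ge1 .
\end{equation}
An ordinary mollification gives the same inequality for
$\phi\in L^2(\R^3)$, with $\co=\co'=\R^3$ and without the term in
$\ell^{-2}$.

Since $S_d$ acts on each variable separately, for $G\in L^2(\mu)$ and
$N\le\lambda\ell^2$ we have
\begin{equation}\label{Dd}
\sum_{n=1}^Nn\,n!\;\E\int\mathcal E(G_n)\le C\|G\|_1^2 .
\end{equation}
Here $\mathcal E$ acts on $x_1$ and the integral is over the other
variables. Likewise $n!\,\E\int\mathcal E(G_n)\le C\|G\|_1^2$ for every
$n\ge1$.

\medskip
\noindent{\bf Proof of Lemma \ref{bounds}.}
(a) We have $\langle I_n(f),G\rangle=n!\,\E\int fG_n$. Apply the Schwarz
inequality on the support of $f$, and then \eqref{hardy} to $G_n$ in the
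variable $x_1$.

(b) Keep only the term $n=1$ in \eqref{Dc} and restrict it to $x_1\in\co'$:
\[
\E\int_{x_1\in\co'}b(x_1-x_2)
\bigl(Q[G_1(z_1)+G_1(z_2)+2G_2(z_1,z_2)]\bigr)^2\le2\cd_c(G).
\]
By \eqref{hardy}, the contribution of $G_2$ is at most $C\|G\|_1^2$. By
\eqref{Dd}, so is the error made in replacing $G_1(x_2,v_2)$ by
$G_1(x_1,v_2)$. As the ball is convex,
$\int_\co b(x_1-x_2)dx_2\ge\frac12\int b$. We obtain
\[
\E\int_{\co'}dx\int G_1(x,\cdot)\,L_BG_1(x,\cdot)\,d\gamma\le C\|G\|_1^2 ,
\]
and (b) follows from the spectral gap of $L_B$.

(c) Since $\Pi_i(v_i-V)=0$, the scalar product of the sum with $G$ equals
\[
\mu\Bigl(\sum_{x_i\in\cs}\Phi(x_i)\cdot(v_i-V)\,(1-\Pi_i)G\Bigr).
\]
Now use the Schwarz inequality and
$\cd_b(G)=\alpha\,\mu\bigl(\sum_{x_i\in\cs}((1-\Pi_i)G)^2\bigr)$.

(d) Expanding $\Psi$ in a basis, we reduce to the kernels
$f_n=\psi_R(\bar x)r_n$, with a scalar function $\psi$ and a fixed
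$r\in\cg$ of maximal degree $N$. Let $0\le\theta\le1$ be smooth, supported
in $\co'$ and equal to one for $(1+\delta/2)R\le|x|\le\ell/8$, with
$\|\nabla\theta\|_{L^3}\le C_\delta$. Write
$\theta\phi=\theta\bar\phi+\theta(\phi-\bar\phi)$. From \eqref{smooth} and
the Sobolev inequality we get
\[
\iint_{\R^6}b(x-y)|(\theta\phi)(x)-(\theta\phi)(y)|^2\le C_\delta\,\mathcal E(\phi).
\]
For large $R$ the integral $\int f_nG_n$ does not change if $G_n$ is
multiplied by $\theta(x_1)\cdots\theta(x_n)$. We apply the last bound in
one variable, use $\theta\le1$ in the others, and sum with \eqref{Dd}. This
gives
\[
\Bigl\|\sum_nI_n(f_n)\Bigr\|_{-1}^2\le C_\delta\sum_nn!\int f_nK^{-1}f_n
=\frac{C_\delta}{(2\pi)^3}\int|\widehat{\psi_R}(q)|^2
\sum_{n=2}^N\la r_n,K_q^{-1}r_n\ra\,dq ,
\]
where $K_q$ is the multiplier $\sum_j\hat K(k_j+q/n)$. Since $\sum_jk_j=0$,
this multiplier is at least $c\min(1,\sum_j|k_j|^2)$, uniformly in $q$. By
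dominated convergence the last sum is a bounded continuous function of $q$,
equal to $\|r\|_-^2$ at $q=0$. Finally
$(2\pi R)^{-3}|\widehat{\psi_R}|^2dq$ converges to $\|\psi\|_{L^2}^2$ times
the Dirac mass at zero. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{Xi}.}
We have $\langle I_1(v\cdot\Xi),G\rangle=\int_\co\Xi\cdot\phi$, where
$\phi(x)=\E\int vG_1(x,v)\gamma(dv)$ satisfies
$\mathcal E(\phi)\le C\|G\|_1^2$. The field $\Xi$ is supported in
$\{|x|\le CR\}$. It is $O(R^{-1})$ within a bounded distance from the
surface and $O(R^{-2})$ elsewhere, so $\|\Xi\|_{L^2}=O(1)$. By
\eqref{smooth} we may replace $\phi$ by $\bar\phi$, with an error
$O(\|G\|_1)$.

We symmetrize and write
$\bar\phi(x+h)-\bar\phi(x)=\int_0^1\nabla\bar\phi(x+th)h\,dt$. This gives
$-\int_\co\Delta^Ru_R\cdot\bar\phi=\int_{\R^3}\Sigma:\nabla\bar\phi$, with
\[
\Sigma(x)=\tfrac12\bigl(\kappa+\tfrac12\bigr)\int_0^1\!\!\int b(h)
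\bigl[u_R(x+h-th)-u_R(x-th)\bigr]\otimes h\,dh\,dt .
\]
The integral is restricted to those $(t,h)$ for which both points lie in
$\co$. Within a bounded distance from the surface, $\Sigma=O(R^{-1})$.
Further inside the ball $\Sigma=0$, and further outside
$\Sigma=\eta_0R^{-1}(\nabla u)_R+O(R^{-2})$. Thus
$\Sigma-\eta_0R^{-1}(\nabla u)_R\mathbf 1_\co$ is bounded in $L^2$.

Put $\varphi(y)=\bar\phi(Ry)$. Integrating $\nabla\bar\phi$ along radii, we
find
\[
\Bigl|\int\sigma^R\cdot\bar\phi-R\int_{S^2}\sigma\cdot\varphi\Bigr|
\le\frac CR\int_\cs|\nabla\bar\phi|\le C\|\nabla\bar\phi\|_{L^2}.
\]
Hence, up to $O(\|G\|_1)$, the integral $\int_\co\Xi\cdot\phi$ is $R$ times
the expression in \eqref{weak}, with $\Lambda\nabla u$ replaced by
$\eta_0\nabla u+(\Lambda_g-\eta_0)\Psi$. The difference of these two
matrices is
\[
\chi(\Lambda_g-\Lambda)\nabla u+(1-\chi)(\eta_0-\Lambda)\nabla u ,
\]
whose norm in $L^2(|y|>1)$ is at most $C_u(\ve_2+\sqrt\delta)$. The lemma
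follows from \eqref{weak}, because
$\|\nabla\varphi\|_{L^2}=R^{-1/2}\|\nabla\bar\phi\|_{L^2}\le CR^{-1/2}\|G\|_1$.
\qed

\medskip
\noindent{\bf Proof of Lemma \ref{stokes}.}
We start from the classical solution of $su-\eta\Delta u+\nabla p=0$ in
$\{|y|>1\}$. Let $\rho=|y|$, let $\vartheta$ be the angle between $y$ and
$e$, and let $\nu,e_\vartheta$ be the corresponding unit vectors. Put
$k=\sqrt{s/\eta}$ and
\[
u=h(\rho)\cos\vartheta\;\nu-\bigl(h+\tfrac12\rho h'\bigr)\sin\vartheta\;e_\vartheta,
\qquad p=\frac{s+c\eta(1+k)}{2\rho^2}\cos\vartheta,
\]
where
\[
h(\rho)=\frac1{\rho^3}\Bigl(1+c\int_1^\rho te^{-k(t-1)}dt\Bigr),\qquad
c=\frac{3(\beta+2\eta_s)}{\beta+2\eta_s+\eta(1+k)} ,
\]
and $c=3$ if $\beta=\infty$. A field of this form is divergence free for
any $h$. For $s>0$, the field $u$ is the sum of the harmonic field
$-\nabla p/s$ and a multiple of
$\operatorname{curl}\operatorname{curl}(\rho^{-1}\exp(-k\rho)\,e)$. So it
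solves the equation, and the case $s=0$ follows by continuity. Note that
$\dv\Lambda\nabla u=\eta\Delta u$.

On $S^2$ a direct computation gives
\begin{gather*}
u-e=\tfrac12(3-c)\sin\vartheta\;e_\vartheta,\qquad
(\Lambda\nabla u)\nu=q\nu+\sigma,\\
q=2\eta_s(c-3)\cos\vartheta,\qquad
\sigma=\tfrac12\bigl[2\eta_s(c-3)+c\eta(1+k)\bigr]\sin\vartheta\;e_\vartheta .
\end{gather*}
With our choice of $c$, condition \eqref{bc} holds, and $\sigma=\beta(u-e)$
for finite $\beta$. Moreover
\begin{equation}\label{force}
\int_{S^2}\bigl[(q-p)\nu+\sigma\bigr]
=-\Bigl(\frac{2\pi s}3+2\pi c\eta(1+k)\Bigr)e=-\zeta(s)e .
\end{equation}

Extend $q$ to a smooth function supported in a thin shell, with small $L^2$
norm, and replace $p$ by $p-q$. For $\varphi\in C_c^\infty$, an integration
by parts shows that the expression in \eqref{weak} is then
$\int_{|y|>1}q\dv\varphi$.

Finally, multiply $h$ and $p$ by $\theta(\rho/\rho_0)$, where $\theta$ is a
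smooth cutoff equal to one on $[0,1]$. This changes $\nabla u$ and $p$ by
$O(\rho^{-2})$, and $su$ by $O(\rho^{-3})$, and only for $\rho\ge\rho_0$.
As $\rho_0\to\infty$ the first two changes vanish in $L^2$ and the third in
$L^{6/5}$. Integrating the change of pressure by parts and using the
Sobolev inequality, we obtain \eqref{weak}. Identity \eqref{drag} follows
from \eqref{force}. We extend $u$ and $p$ smoothly inside the unit ball.
\qed

\section{The fluctuation-dissipation equation}

\noindent{\bf Proof of Theorem \ref{FD} and Proposition \ref{GK}.}
Let $\ch_n$ be the completion of the degree $n$ part of $\cg$ for
$\la\cdot,\cdot\ra$. For translation invariant functions of $n+1$ variables
put
\[
(\xi,\xi')=\tfrac12\,n\,n!\int'b(x_1-x_2)\,\xi\,\xi',\qquad|\xi|^2=(\xi,\xi).
\]
Then \eqref{L} says that
\begin{equation}\label{form}
\la f,Lg\ra=\la f,(A-K)g\ra-\sum_{n\ge1}\bigl(\xi_n(f),\xi_n(g)\bigr).
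\end{equation}
The operator $B_1$ is bounded on each $\ch_n$. We apply the whole space
version of \eqref{hardy} in $x_1$, with $x_2$ fixed, and get
\begin{equation}\label{B2}
|B_2f_{n+1}|^2\le Cn\,\la f_{n+1},Kf_{n+1}\ra ,
\end{equation}
with $C$ independent of $n$.

\smallskip
\emph{Step 1: the range of $L$.}
Let $\ch_-$ be the completion, for $\|\cdot\|_-$, of the space of $f\in\cg$
such that $f_1$ is orthogonal to the collision invariants. It contains
$L\cg$, and it contains $w_E$ for traceless $E$. We claim that $L\cg$ is
dense in $\ch_-$.

A continuous functional on $\ch_-$ is represented by a sequence $f=(f_n)$.
Here $f_1\in L^2(\gamma)$ is orthogonal to the collision invariants. For
$n\ge2$, $f_n$ is a function of the wave numbers and the velocities, and
the numbers $\ck_n=\la f_n,Kf_n\ra$ are summable. By \eqref{B2}, $B_2f_n$
is well defined. Suppose that $f$ vanishes on $L\cg$. We show by induction
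that $B_1f_n$ is also well defined, and that
\begin{equation}\label{level}
\ck_n+(\xi_n,B_1f_n)+(\xi_{n-1},B_2f_n)=0,
\end{equation}
where $\xi_n=\xi_n(f)$. For $n=1$ the first and last terms are absent.

For $n=1$ we have $(\xi_1,B_1g)=0$ for every polynomial $g$, hence also for
$g=f_1$. For $n\ge2$ and $g\in\cg$ of pure degree $n$, the equation
$\la f,Lg\ra=0$ reads
\begin{equation}\label{test}
\la f_n,(A-K-B_1^*B_1)g\ra=(\xi_{n-1},B_2g)+(B_2f_{n+1},B_1g).
\end{equation}
By continuity it holds for kernels $g$ which are polynomials in the
velocities with Schwartz coefficients.

Let $P_\delta$ be the Fourier projection on
$\{\delta<\sum_j|k_j|^2<1/\delta\}$, so that $P_\delta f_n\in\ch_n$. The
operators $A$, $K$ and $B_1^*B_1$ are sums of translation invariant
operators acting on one variable each. Therefore they commute with
$P_\delta$. For $g$ in the range of $P_\delta$, all the terms of
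\eqref{test} except the one with $A$ are continuous in the norm of $\ch_n$.
Polynomials are dense in $L^2$ of a Gaussian measure with polynomial
weight. It follows that $AP_\delta f_n\in\ch_n$, and that \eqref{test}
extends to $g=P_\delta f_n$. For this $g$ the term with $A$ vanishes, since
$A$ is multiplication by $i\sum_jk_j\cdot v_j$. Thus
\[
\la P_\delta f_n,KP_\delta f_n\ra+|B_1P_\delta f_n|^2
+(\xi_{n-1},B_2P_\delta f_n)+(B_2f_{n+1},B_1P_\delta f_n)=0 .
\]
This shows that $B_1P_\delta f_n$ stays bounded as $\delta\to0$. Its
increments in $\delta$ are orthogonal, because $P_\delta$ commutes with
$B_1^*B_1$. So it converges, and we call the limit $B_1f_n$. It satisfies
$\la f_n,B_1^*B_2g\ra=(B_1f_n,B_2g)$ for $g\in\cg$ of degree $n+1$, which
is what is needed to write \eqref{test} at the next level. In the limit we
obtain \eqref{level}.

We now sum \eqref{level} over $n\le N$ and use \eqref{B2}:
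\[
\sum_{n=2}^N\ck_n+\sum_{n=1}^{N-1}|\xi_n|^2
=-|B_1f_N|^2-(B_2f_{N+1},B_1f_N)
\le\tfrac14|B_2f_{N+1}|^2\le CN\ck_{N+1}.
\]
Since $\sum\ck_n<\infty$, we have $\liminf N\ck_{N+1}=0$. Hence $f_n=0$ for
$n\ge2$, and $B_1f_1=\xi_1=0$. So $f_1$ is a collision invariant and must
vanish. This proves the claim.

\smallskip
\emph{Step 2: choice of the corrector.}
By Step 1 there is $g\in\cg$ for which $r=w_E+Lg$ has an arbitrarily small
norm $\|r\|_-$. The operator $L_B$ is symmetric and preserves the spaces of
polynomials of bounded degree. So $g'=L_B^{-1}r_1$ is a polynomial, and by
the spectral gap its norm is at most $C\|r\|_-$. We have
$Lg'=-r_1-B_2^*B_1g'$. By \eqref{B2}, replacing $g$ by $g+g'$ removes $r_1$
and multiplies $\|r\|_-$ by at most a constant. We do this for $E$ in a
basis, extend linearly, and average over $O(3)$. We obtain equivariant maps
$g$ for which $r_E$ has no component of degree one and
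$\sup_{|E|=1}\|r_E\|_-$ is as small as we wish.

\smallskip
\emph{Step 3: the viscosity.}
Consider the gas without the ball, with $\ell$ large. For $f\in\cg$ write
$I(f)=\sum_nI_n(f_n)$. We fix $E$ and omit it from $w,g,r$. The process
$J_E(t)-\int_0^tI(w)$ is a martingale. Adding to it the Dynkin martingale
of $I(g)$, we get
\begin{equation}\label{J}
J_E(t)=\cm^g_t+I(g)_0-I(g)_t+\int_0^tI(r).
\end{equation}
The martingale $\cm^g$ has jumps $\Delta J_E+\Delta I(g)$, and
$\E(\cm_t^g)^2=2t\ell^3q_g$, where
\begin{equation}\label{qg}
q_g=\eta_0|E|^2-2\la w_2,g\ra-\la g,Lg\ra=E:\Lambda_gE-\la g,r\ra .
\end{equation}
The term $\eta_0|E|^2$ comes from $(\Delta J_E)^2$, because $v_i$ in a jump
and $\Delta v_i$ in a collision both have covariance $I$. The cross term is
computed by detailed balance, since $\Delta J_E$ changes sign when an event
is reversed. The displacements contribute no cross term, as
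$\int b(h)h\,dh=0$. Keeping only these events, we see that
\begin{equation}\label{low}
q_g\ge\frac\kappa6|E|^2\int b(h)|h|^2dh+\la g,Kg\ra .
\end{equation}

We apply Lemma \ref{ito} to $I(r)$ with $\lambda=1/t$, using only the part
$\cd_d$ of the Dirichlet form. By convergence of Riemann sums,
\[
\limsup_{\ell\to\infty}\frac1{t\ell^3}\E\Bigl(\int_0^tI(r)\Bigr)^2
\le C\la r,(t^{-1}+K)^{-1}r\ra\le C\|r\|_-^2 .
\]
Since $\E I(g)^2=O(\ell^3)$, identity \eqref{J} gives
\[
\limsup_{t\to\infty}\limsup_{\ell\to\infty}
\Bigl|\Bigl(\frac{\E J_E(t)^2}{2t\ell^3}\Bigr)^{1/2}-q_g^{1/2}\Bigr|\le C\|r\|_- .
\]
The process $J_E$ does not depend on $g$. Hence $q_g$ converges as
$\|r\|_-\to0$, and its limit is the limit in Proposition \ref{GK}. By
\eqref{low} this limit is positive for $E\ne0$, and
$|\la g,r\ra|\le q_g^{1/2}\|r\|_-\to0$. By \eqref{qg}, $E:\Lambda_gE$ has
the same limit.

Finally $\Lambda_g$ is equivariant. By Schur's lemma it is a multiple of
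the identity on the traceless symmetric matrices, and also on the
antisymmetric ones. The two multiples therefore converge to positive
numbers, which we call $2\eta_s$ and $2\eta_a$. Thus
$\Lambda_g\to\Lambda$, and both statements are proved. \qed

\section{Comments}

\noindent 1) The smooth ball.

\noindent For $\alpha=0$ the ball interacts with the gas only through
elastic reflections, and $\zeta=12\pi\eta\eta_s/(\eta+2\eta_s)$. If
$\eta_a$ were zero, this would be the classical value $4\pi\eta$, and
\eqref{zeta} at $s=0$ would be Sutherland's formula for partial slip. The
coefficient $\eta_a$ is present because the noise does not conserve angular
momentum. The resulting reduction of the friction is known from simulations
of multiparticle collision dynamics \cite{TWGW}. It does not occur for
$\beta=\infty$.

\medskip
\noindent 2) The long time tail.

\noindent For every $\beta$, the right hand side of \eqref{vacf} equals
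$\zeta^{-1}-\sqrt s/(6\pi\eta^{3/2})+O(s)$ as $s\to0$. This is the
singularity which corresponds to the tail $\frac23(4\pi\eta t)^{-3/2}$ of
the autocorrelation of one velocity component, found in \cite{AW},
\cite{ZB}. Our statement concerns the limit $R\to\infty$, not the tail at
fixed $R$.

\medskip
\noindent 3) Questions left open.

\noindent The assumption $\kappa>0$ enters through \eqref{Dd} and
\eqref{B2}. Without it an isolated molecule feels no noise, and these
bounds would have to come from the free flight. Also, \eqref{Dlim} bounds
the upper and lower limits of $\E|X_t-X_0|^2/6t$, but we have not proved
that they coincide at fixed $R$. Finally, Theorem \ref{th1} concerns forces
which vanish as $R\to\infty$; it does not describe the steady state under a
fixed force.

\end{document}
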